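# The supercritical Lane–Emden equation without growth assumptions: half-spaces and $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $p>5$ the Dirichlet problem for $-\Delta u=u^p$ has no positive solution in a half-space of any dimension $n\ge3$. No boundedness, growth, monotonicity or stability is assumed. Together with the theorem of Gidas and Spruck, this settles the half-space Liouville problem in dimension three for every $p>1$. We also show that for $p>5$ every positive entire solution in $\mathbb R^3$ is radial, and we classify isolated singularities in $\mathbb R^3$. The main tool is a universal energy estimate valid for all positive solutions.

## 1. Introduction

We study positive classical solutions of
$$-\Delta u=u^p. \tag{1.1}$$
Let $p_S=\frac{n+2}{n-2}$ and $a=\frac2{p-1}$.

### Previously known results

**Half-spaces.** It is a long-standing problem whether (1.1) can have a positive solution in $\mathbb R^n_+$ that vanishes on the boundary. Gidas and Spruck [GS1] excluded this for $1<p\le p_S$. For $p>p_S$, nonexistence is known for:

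- bounded solutions, by Dancer [D] and Farina [F] in certain ranges of $p$, and by Chen, Lin and Zou [CLZ] for all $p$;
- solutions that are monotone in $x_n$, or bounded on finite strips, by Dupaigne, Sirakov and Souplet [DSS];
- solutions that are stable outside a compact set, by Dupaigne, Farina and Petitt [DFP].

The recent extensions to systems [LS, CHZ] also assume monotonicity or stability. Li and Souplet [LS] note that monotonicity of arbitrary classical solutions is unknown for $n\ge3$. To our knowledge, the unrestricted problem was open for every $n\ge3$ and every $p>p_S$. For epigraphs bounded from below, Beuvin, Farina and Sciunzi [BFS] proved nonexistence results for bounded solutions.

**Entire solutions and singularities.** For $p\le p_S$, entire solutions were classified in [GS2, CGS]. For $n=3$ and $p>5$ the following conditional results are known. We use them only to deduce Theorem 2(b), (c) from Theorem 2(a).

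- **(Z)** (Zou [Z].) A positive solution in $\mathbb R^3$ with $u=O(|x|^{-a})$ at infinity is radial about some point.
- **(BV)** (Bidaut-Véron and Véron [BV].) A positive solution in $B_1\setminus\{0\}\subset\mathbb R^3$ with $u=O(|x|^{-a})$ at $0$ either extends smoothly to $B_1$, or satisfies $|x|^au(x)\to[a(1-a)]^{1/(p-1)}$ as $x\to0$.

### New results

**Theorem 1.** *Let $p>5$. Equation (1.1) has no positive solution $u\in C^2(\Omega)\cap C(\overline\Omega)$ with $u=0$ on $\partial\Omega$ in either of the following cases:*

*(a) $\Omega=\mathbb R^n_+$, for any $n\ge3$;*

*(b) $\Omega\subset\mathbb R^3$ is the epigraph of a globally Lipschitz function of class $C^{2,\alpha}_{\rm loc}$, not necessarily bounded from below.*

By [GS1], the Liouville theorem in $\mathbb R^3_+$ therefore holds for every $p>1$.

**Theorem 2.** *Let $n=3$ and $p>5$.*

*(a) Every positive solution in $\{|x|>1\}$ is $O(|x|^{-a})$ at infinity. Every positive solution in $\{0<|x|<1\}$ is $O(|x|^{-a})$ at $0$.*

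*(b) Every positive solution in $\mathbb R^3$ is radially symmetric about some point.*

*(c) Every positive solution in $B_1\setminus\{0\}$ either extends smoothly to $B_1$, or satisfies $|x|^au(x)\to[a(1-a)]^{1/(p-1)}$ as $x\to0$.*

Both theorems rest on a Harnack-type inequality for the energy density
$$W=|\nabla u|^2+u^{p+1}.$$
We write $\langle f\rangle_B$ for the mean of $f$ over $B$.

**Theorem 3.** *Let $n\ge3$ and $p>5$. Every positive solution in $B_{2R}(x)$ satisfies*
$$\langle W\rangle_{B_R(x)}\le CR^{-2}\langle u\rangle_{B_R(x)}^2\le C'R^{-2-2a},$$
*where $C,C'$ depend only on $n$ and $p$.*

Theorem 3 fails for $p=5$ in every dimension $n\ge 3$, as one sees from $u=3^{1/4}\lambda^{1/2}(\lambda^2+x_1^2+x_2^2+x_3^2)^{-1/2}$ with $\lambda\to0$. We do not settle the half-space problem in the remaining range $n\ge4$, $p_S<p\le5$.

### Method

The strategy for Theorem 1 has a parallel in [BFS], where a cap of an epigraph is split into two parts. On a *core*, normalized translates of $u$ are controlled by Harnack's inequality. The *remainder* has short vertical sections. This gives an integral inequality with a small constant, which is iterated over cylinders. Both steps in [BFS] need the difference quotients of the nonlinearity along $u$ to be bounded on strips.

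We apply a similar splitting to $W$, instead of to the difference between $u$ and its reflection. On the core, Theorem 3 replaces Harnack's inequality. A layer with sections of relative length $\delta$ turns out to carry a fraction $O(\delta)$ of the surrounding energy, so it can be absorbed without any growth assumption.

Theorem 3 comes from a conflict of dimensions. For $p>5$, conservation of the stress tensor prevents a large amount of energy from concentrating in codimension greater than $2$. But $\varepsilon$-regularity forces it to do so. The first fact is a quantitative relative of the dimension estimates for PDE-constrained measures in [ADHR]. Heat flow was used for estimates of that kind by Stolyarov [St].

### Notation

Throughout, $n\ge3$, $p>5$, and
$$0<a<\tfrac12,\qquad d=n-2-2a>0,\qquad \kappa=\frac12-\frac1{p+1}=\frac1{2+2a}>\frac13 .$$
Constants $c,C>0$ depend only on $n$ and $p$ unless stated otherwise. Positive solutions are smooth in the interior. If $u$ is a solution, so is $u_{x,r}(y)=r^au(x+ry)$, and the integral of its energy density over $B_1$ equals $r^{-d}\int_{B_r(x)}W$.

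## 2. Preliminaries

For $k>0$ let $\Phi_k(s)=\int_0^s\min(\sigma,k)\,d\sigma$. Then $0\le\Phi_k(u)\le ku$, and
$$\tfrac12u^2=\Phi_k(u)+\tfrac12(u-k)_+^2,\qquad \Delta\Phi_k(u)=\mathbf 1_{\{u\le k\}}|\nabla u|^2-\min(u,k)u^p . \tag{2.1}$$

**Lemma 2.1.** *Let $u$ be a positive solution in $B_2$ and let $m=\int_{B_1}u$. Then, for all $k>0$,*
$$m\le C,\qquad \int_{B_{3/4}}u^p\le Cm,\qquad \int_{B_{1/2}\cap\{u\le k\}}|\nabla u|^2\le Ckm .$$

*Proof.* Let $q=2p/(p-1)$, and let $0\le\zeta\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Testing (1.1) with $\zeta^q$ gives
$$\int u^p\zeta^q\le C\int u\zeta^{q-2}\le C\Big(\int u^p\zeta^q\Big)^{1/p},$$
so $m\le C$. For the second bound, test (1.1) with a cutoff supported in $B_1$. For the third, test the second identity in (2.1) with a cutoff supported in $B_{3/4}$. ∎

Next we recall the monotonicity formula. Fix a centre $z$, put $v(t,\theta)=e^{at}u(z+e^t\theta)$ for $\theta\in S=\mathbb S^{n-1}$, and let $\ell=a(n-2-a)$. Then
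$$v_{tt}+d\,v_t+\Delta_\theta v-\ell v+v^p=0. \tag{2.2}$$
Multiplying by $v_t$ shows that
$$H(t)=\int_S\Big(\frac12|\nabla_\theta v|^2+\frac\ell2v^2-\frac{v^{p+1}}{p+1}-\frac12v_t^2\Big)\quad\text{satisfies}\quad H'=d\int_Sv_t^2. \tag{2.3}$$
If $u$ is $C^1$ near $z$, then $H(-\infty)=0$. Since $H(T)\le\int_T^{T+1}H$, we get
$$2d\int_{-\infty}^T\!\int_Sv_t^2\le\int_T^{T+1}\!\!\int_S\big(|\nabla_\theta v|^2+\ell v^2\big). \tag{2.4}$$
These formulas also hold for Dirichlet solutions in $\mathbb R^n_+$, with $z=0$ and $S$ the upper hemisphere.

The next lemma is a form of Pacard's $\varepsilon$-regularity theorem [P]. We include a proof.

**Lemma 2.2.** *There are $\varepsilon_0,C_0>0$ with the following property. If $u$ is a positive solution in $B_r(x)$ and $\int_{B_r(x)}|\nabla u|^2\le\varepsilon_0r^d$, then $u(x)\le C_0r^{-a}$.*

*Proof.* By scaling, it suffices to show that $\int_{B_8}|\nabla u|^2\le\varepsilon$ implies $u(0)\le2^a$ when $\varepsilon$ is small.

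Testing (1.1) with a cutoff and integrating by parts once gives $\int_{B_4}u^p\le C\varepsilon^{1/2}$. Hence $\int_{B_4}u^2\le C\varepsilon^{1/p}$. By (2.4), for any centre $z\in B_1$,
$$\int_{-\infty}^0\int_Sv_t^2\le C\varepsilon^{1/p}. \tag{2.5}$$

Suppose $u(0)>2^a$. Let $z$ maximize $(1-|z|)^au(z)$ over $\overline B_1$, and put $\lambda=u(z)^{-1/a}$. Then $\lambda<(1-|z|)/2$, so $w=u_{z,\lambda}$ satisfies $w(0)=1$ and $w\le2^a$ in $B_1$. By the interior gradient estimate, $aw+y\cdot\nabla w\ge a/2$ for $|y|\le c$, with $c<1$. This means that
$$v_t(t+\log\lambda,\theta)\ge\tfrac a2e^{at}\qquad\text{for }t\le\log c,$$
which contradicts (2.5) for small $\varepsilon$. ∎

## 3. An entropy bound

Let $\mathbb T=\mathbb R^n/\mathbb Z^n$ and $P_t=e^{t\Delta}$. In this section spatial integrals are over $\mathbb T$. The next lemma is where $\kappa>1/3$ is used.

**Lemma 3.1.** *Let $\delta>0$, $0<\tau<1/e$ and $L=\log(1/\tau)$. Let $A$ be a smooth field of symmetric positive semidefinite matrices on $\mathbb T$. Suppose that $\rho=\operatorname{tr}A$ satisfies $\rho\ge\tau$ and $\int\rho=1+\tau$. Put $F=\operatorname{div}A-\kappa\nabla\rho$. Then*
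$$\int\rho\log P_\tau\rho\le(1+\delta)L+C_\delta+C_\delta\sqrt L\int_\tau^1t^{-1/2}\|P_tF\|_{L^1}\,dt .$$

*Proof.* Constants may depend on $\delta$. For $\tau\le t\le1$ define
$$\rho_t=P_t\rho,\qquad M=\frac{P_tA}{\rho_t},\qquad g=\nabla\log\rho_t,$$
$$I(t)=\int\rho_t|g|^2,\qquad J(t)=\int\rho_t|\nabla M|^2 .$$
The matrix $M$ is positive semidefinite and has trace $1$.

*Step 1: heat flow identities.* Regard $\rho$ as a periodic function on $\mathbb R^n$. Then $e^{|x|^2/4t}\rho_t(x)$ is a positive superposition of the exponentials $e^{x\cdot y/2t}$, so it is log-convex. This gives the flat case of Hamilton's matrix Harnack inequality [H]:
$$D^2\log\rho_t\ge-\frac1{2t}\,\mathrm{Id}. \tag{3.1}$$
By Taylor's formula, $\log\rho_t(x+2tg(x))\ge\log\rho_t(x)+t|g(x)|^2$. Since $\tau\le\rho_t\le C\tau^{-n/2}$, it follows that
$$|g|\le C\sqrt{L/t}. \tag{3.2}$$

Direct computation gives
$$\frac d{dt}\int\rho_t\log\rho_t=-I(t),\qquad(\partial_t-\Delta)\big(\rho_t|M|^2\big)=-2\rho_t|\nabla M|^2. \tag{3.3}$$
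Here $|M|\le1$ is the Hilbert–Schmidt norm. Integrating the second identity yields
$$\int_\tau^1J(t)\,dt\le1. \tag{3.4}$$
Finally, $P_t$ commutes with derivatives, so
$$\rho_t(M-\kappa\,\mathrm{Id})g=P_tF-\rho_t\operatorname{div}M. \tag{3.5}$$

*Step 2: a spectral cutoff.* Fix $\epsilon\in(0,\frac12)$ with $\frac{2+\epsilon}{2(1-\epsilon)}\le1+\delta$. We claim that there is a polynomial $\chi\ge0$ with $\chi(\kappa)=1$ and
$$\operatorname{tr}\chi(M')\le2+\epsilon$$
for every positive semidefinite matrix $M'$ of trace $1$.

Indeed, since $\kappa>1/3$, there is a continuous $\chi_0:[0,1]\to[0,1]$ that vanishes on $[0,\frac13]$ and has $\chi_0(\kappa)=1$. At most two eigenvalues of $M'$ exceed $\frac13$, so $\operatorname{tr}\chi_0^2(M')\le2$. Take $\chi=q^2/q(\kappa)^2$, where $q$ is a polynomial sufficiently close to $\chi_0$ on $[0,1]$.

As $\chi(\kappa)=1$, we can write $1=\chi(s)+\omega(s)(s-\kappa)$ with $\omega$ a polynomial.

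*Step 3: the bound on $I$.* By this decomposition and (3.5),
$$I=\int\nabla\rho_t\cdot\chi(M)g+\int\omega(M)g\cdot\big(P_tF-\rho_t\operatorname{div}M\big).$$
By (3.2), the second integral is at most $C\sqrt{L/t}\,\|P_tF\|_{L^1}+C\sqrt{IJ}$.

In the first integral we integrate by parts. Using $\chi(M)\ge0$, (3.1) and $|\nabla(\chi(M))|\le C|\nabla M|$, we find that it equals
$$-\int\rho_t\,\chi(M):D^2\log\rho_t-\int\rho_t\,g\cdot\operatorname{div}\chi(M)\le\frac{(2+\epsilon)(1+\tau)}{2t}+C\sqrt{IJ}.$$
Since $C\sqrt{IJ}\le\epsilon I+C'J$, we obtain
$$I(t)\le\frac{(1+\delta)(1+\tau)}t+CJ(t)+C\sqrt{L/t}\,\|P_tF\|_{L^1}.$$
Integrate over $[\tau,1]$, and use (3.3), (3.4), $\rho_1\le C$ and $\tau L\le1$. This bounds $\int\rho_\tau\log\rho_\tau$ by the right-hand side of the lemma.

Finally, $f=\log\rho_\tau$ satisfies $\Delta f\ge-n/(2\tau)$ by (3.1). Hence $P_\tau f-f=\int_0^\tau P_s\Delta f\,ds\ge-n/2$, and
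$$\int\rho f\le\int\rho\,P_\tau f+n=\int\rho_\tau\log\rho_\tau+n. \qquad ∎$$

## 4. Proof of Theorem 3

**Proposition 4.1.** *For each $K\ge1$ there is $C_K$ such that every positive solution in $B_2$ satisfies*
$$\int_{B_{1/8}}|\nabla u|^2\le\frac1K\int_{B_{1/4}}|\nabla u|^2+C_K\int_{B_1}u .$$

*Proof.* Fix $\eta\in C_c^\infty(B_{1/4})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/8}$. Put
$$\Lambda=\int\eta|\nabla u|^2,\qquad m=\int_{B_1}u .$$
If the proposition fails for some $K$, there is a sequence of solutions, whose index we omit, with
$$\int_{B_{1/4}}|\nabla u|^2\le K\Lambda,\qquad\frac\Lambda m\to\infty .$$
Define $r\to0$ by $\Lambda=mr^{-3a/2}$, and let $\tau=r^2$ and $L=\log(1/\tau)$. Regard $B_{1/2}$ as a subset of $\mathbb T$, and set
$$A=\frac\eta\Lambda\,\nabla u\otimes\nabla u+\frac\tau n\,\mathrm{Id},\qquad\rho=\operatorname{tr}A=\frac{\eta|\nabla u|^2}\Lambda+\tau .$$
We prove incompatible upper and lower bounds for $\int\rho\log P_\tau\rho$.

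*Upper bound.* By (1.1) and the identity $\Delta(u^2/2)=|\nabla u|^2-u^{p+1}$,
$$\operatorname{div}(\nabla u\otimes\nabla u)=\nabla\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)=\kappa\nabla|\nabla u|^2+\frac1{p+1}\nabla\Delta\frac{u^2}2 .$$
So $F=\operatorname{div}A-\kappa\nabla\rho$ satisfies
$$\Lambda F=\big(\nabla u\otimes\nabla u-\kappa|\nabla u|^2\,\mathrm{Id}\big)\nabla\eta+\frac\eta{p+1}\nabla\Delta\frac{u^2}2 .$$
The first term has $L^1$ norm at most $CK\Lambda$.

For the second term, (2.1) gives $\Delta(u^2/2)=f_k+\Delta w_k$, where $f_k=\Delta\Phi_k(u)$ and $w_k=\frac12(u-k)_+^2\le k^{2-p}u^p$. By (2.1) and Lemma 2.1,
$$\|f_k\|_{L^1(B_{1/4})}\le Ckm,\qquad\|w_k\|_{L^1(B_{1/4})}\le Ck^{2-p}m .$$
For $t\le1$, moving derivatives onto $\eta$ and the heat kernel gives
$$\|P_t(\eta\,\partial^\alpha f)\|_{L^1}\le C_\alpha t^{-|\alpha|/2}\|f\|_{L^1(B_{1/4})}.$$
Choose $k=t^{-a/2}$, so that $k^{1-p}=t$. Then
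$$\|P_tF\|_{L^1}\le CK+C\frac m\Lambda\big(t^{-1/2}k+t^{-3/2}k^{2-p}\big)\le CK+Cr^{3a/2}t^{-(1+a)/2}.$$
Therefore $\int_\tau^1t^{-1/2}\|P_tF\|_{L^1}\,dt\le CK+Cr^{a/2}$, which is bounded along the sequence. Since $\delta$ in Lemma 3.1 is arbitrary,
$$\limsup\frac1L\int\rho\log P_\tau\rho\le1. \tag{4.1}$$

*Lower bound.* Let
$$G=\{x\in B_{1/4}:\ u(x)>C_0r^{-a},\ \eta(x)>r^{a/4}\}.$$
By Lemma 2.1 with $k=C_0r^{-a}$,
$$\int_{\mathbb T\setminus G}\rho\le\frac{Cmr^{-a}}\Lambda+Kr^{a/4}+\tau=Cr^{a/2}+Kr^{a/4}+\tau\to0 .$$

Let $x\in G$. Lemma 2.2 gives $\int_{B_r(x)}|\nabla u|^2>\varepsilon_0r^d$. For small $r$ we have $\eta\ge\frac12r^{a/4}$ on $B_r(x)$, and the kernel of $P_\tau$ centred at $x$ is at least $cr^{-n}$ there. Also $\Lambda\le Cr^{-3a/2}$, because $m\le C$. Hence
$$P_\tau\rho(x)\ge c\,r^{3a/2}\,r^{a/4}\,r^{d-n}=c\,r^{-2-a/4}=c\,\tau^{-1-a/8}.$$
Outside $G$ we have $\log P_\tau\rho\ge-L$. It follows that
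$$\liminf\frac1L\int\rho\log P_\tau\rho\ge1+\frac a8,$$
which contradicts (4.1). ∎

**Proof of Theorem 3.** First let $u$ be a positive solution in $B_2$, and let $m=\int_{B_1}u$. We use Simon's absorption argument [Si]. Put
$$Q=\sup\Big\{s^{2+a}\int_{B_{s/8}(x)}|\nabla u|^2:\ B_s(x)\subset B_1\Big\}<\infty .$$
Since $n-a-d=2+a$, Proposition 4.1 applied to $u_{x,s}$ gives
$$s^{2+a}\int_{B_{s/8}(x)}|\nabla u|^2\le\frac{s^{2+a}}K\int_{B_{s/4}(x)}|\nabla u|^2+C_Km .$$
Cover $B_{s/4}(x)$ by $N=N(n)$ balls $B_{s/16}(x_i)$ with $x_i\in B_{s/4}(x)$. Then $B_{s/2}(x_i)\subset B_1$, so
$$Q\le2^{2+a}NK^{-1}Q+C_Km .$$
Choosing $K$ large, we obtain
$$\int_{B_{1/8}}|\nabla u|^2\le Cm. \tag{4.2}$$

We improve this to
$$\int_{B_{1/32}}W\le Cm^2. \tag{4.3}$$
Let $m_0=m_0(n,p)>0$ be small.

- If $m\le m_0$, then (4.2) and Lemma 2.2 give $u\le C$ in $B_{1/16}$. There $u$ solves a linear equation with the bounded potential $u^{p-1}$. Linear interior estimates give $u+|\nabla u|\le Cm$ in $B_{1/32}$, and (4.3) follows.
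- If $m>m_0$, then (4.2), $m\le C$ and Poincaré's inequality bound $u$ in $H^1(B_{1/8})$. Testing (1.1) with $u$ times a cutoff gives $\int_{B_{1/32}}W\le C\le Cm_0^{-2}m^2$.

Now let $u$ be a positive solution in $B_{2R}(x)$. Cover $B_R(x)$ by a bounded number of balls $B_{R/64}(x_i)$ with $x_i\in B_R(x)$, and apply (4.3) to $u_{x_i,R/2}$. This gives
$$\langle W\rangle_{B_R(x)}\le CR^{-2}\langle u\rangle^2_{B_{3R/2}(x)}\le CR^{-2}\langle u\rangle^2_{B_R(x)},$$
where the last step uses that $u$ is superharmonic. Finally, $\langle u\rangle_{B_R(x)}\le CR^{-a}$ by Lemma 2.1. ∎

## 5. Cores and thin layers

Let $\Omega=\{x_n>\gamma(x')\}\subset\mathbb R^n$, where $\gamma\in C^{2,\alpha}_{\rm loc}(\mathbb R^{n-1})$ is globally Lipschitz. Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a positive solution vanishing on $\partial\Omega$. By local boundary regularity, $u$ is $C^2$ up to the boundary.

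The height $h(x)=x_n-\gamma(x')$ is $\beta^{-1}$-Lipschitz for some $\beta\in(0,1]$. In this section constants may also depend on $\beta$. We write $B'$ for balls in $\mathbb R^{n-1}$. For $z\in\mathbb R^{n-1}$ set
$$D(z,R,s)=\{x:\ |x'-z|<R,\ 0<h(x)<s\},$$
$$E(z,R)=\int_{D(z,R,R)}W,\qquad b(x')=|\nabla u(x',\gamma(x'))| .$$
The vertical sections of $D(z,R,s)$ have length $s$.

**Lemma 5.1.** *For $0<\delta\le1/8$ the following hold, with $C$ independent of $\delta$:*
$$\int_{D(z,R,R)\setminus D(z,R,\delta R)}W\le C_\delta R^d, \tag{5.1}$$
$$\int_{D(z,R,\delta R)}W\le C\delta R\int_{B'_{2R}(z)}b^2, \tag{5.2}$$
$$R\int_{B'_{2R}(z)}b^2\le C\,E(z,4R). \tag{5.3}$$

*Proof of (5.1).* Cover the set by at most $C_\delta$ balls of radius $\beta\delta R/2$ centred in it. The doubled balls lie in $\Omega$, so Theorem 3 applies.

*Proof of (5.2).* For $x\in\Omega$ let $s=h(x)$, $B^x=B_{\beta s/2}(x)$ and $x^*=x-2se_n$. Define
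$$\sigma(y)=\frac{|y-x^*|^2}{9s^2},\qquad\psi=(1-\sigma)_+^j .$$
For $j\ge3$,
$$\Delta\psi=\frac{2j}{9s^2}(1-\sigma)_+^{j-2}\big[2(j-1)\sigma-n(1-\sigma)\big].$$
Since $h(x^*)=-s$, we have $\sigma\ge\beta^2/9$ in $\Omega$. Also $\sigma\le25/36$ in $B^x$. So for $j=j(n,\beta)$ large, $\Delta\psi\ge0$ in $\Omega$ and $\Delta\psi\ge cs^{-2}$ in $B^x$. Green's formula
$$\int_\Omega(u\Delta\psi+u^p\psi)=\int_{\partial\Omega}\psi|\nabla u|$$
then gives
$$s^{-1}\langle u\rangle_{B^x}\le C\langle b\rangle_{B'_{3s}(x')}. \tag{5.4}$$
The double of $B^x$ lies in $\Omega$. By Theorem 3 and the Cauchy–Schwarz inequality,
$$\langle W\rangle_{B^x}\le C\langle b^2\rangle_{B'_{3h(x)}(x')}.$$

Integrate this over $x\in D'=D(z,(1+\delta)R,2\delta R)$. By Fubini's theorem in the variables $(x',h)$, and since $1+7\delta\le2$, the integral of the right-hand side is at most $C\delta R\int_{B'_{2R}(z)}b^2$.

For the left-hand side, let $y\in D(z,R,\delta R)$ and $|x-y|<\beta h(y)/4$. Then $\frac34h(y)<h(x)<\frac54h(y)$, $x\in D'$ and $y\in B^x$. By Fubini's theorem again, the integral of the left-hand side is at least $c\int_{D(z,R,\delta R)}W$.

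*Proof of (5.3).* We use the Rellich identity, as in [EL]. The vector field
$$V=\partial_nu\,\nabla u-\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)e_n$$
is divergence free, and $|V|\le CW$. Its outward flux element on $\partial\Omega$ is $-\frac12b^2\,dx'$. Take a Lipschitz cutoff $\zeta\ge0$ that equals $1$ on $D(z,2R,2R)$, vanishes on $\Omega\setminus D(z,4R,4R)$, and has $|\nabla\zeta|\le C/R$. Then
$$\frac12\int_{B'_{2R}(z)}b^2\le-\int_\Omega V\cdot\nabla\zeta\le\frac CR\,E(z,4R). \qquad ∎$$

**Proposition 5.2.** *For all $z$, all $R>0$ and $0<\delta\le1/8$,*
$$E(z,R)\le CR^d,\qquad\int_{B'_R(z)}b^2\le CR^{d-1},\qquad\int_{D(z,R,\delta R)}W\le C\delta R^d .$$

*Proof.* Lemma 5.1 gives
$$E(z,R)\le C_1\delta\,E(z,4R)+C_\delta R^d, \tag{5.5}$$
with $C_1$ independent of $\delta$. Fix $R_0>0$ and let
$$Q=\sup\{R^{-d}E(z,R):\ |z|+8R\le R_0\}.$$
This is finite, because $W$ is locally bounded on $\overline\Omega$ and $d<n$.

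Let $|z|+8R\le R_0$. Cover $D(z,4R,R/2)$ by $N=N(n)$ sets $D(z_i,R/2,R/2)$ with $|z_i-z|<4R$. The pairs $(z_i,R/2)$ are admissible in the definition of $Q$. The rest of $D(z,4R,4R)$ is controlled by (5.1) with $\delta=1/8$. Hence
$$E(z,4R)\le(NQ+C)R^d .$$
Fix $\delta$ in (5.5) so that $C_1N\delta\le\frac12$. Then $Q\le C$, independently of $R_0$. This proves the first bound. The other two follow from (5.3) and (5.2). ∎

**Proof of Theorem 1 for $n=3$.** Here $d-1=-2a<0$. Letting $R\to\infty$ in Proposition 5.2 gives $b\equiv0$. This contradicts (5.4), since $u>0$. ∎

## 6. Proof of Theorem 1 for $n\ge4$

Now $\Omega=\mathbb R^n_+$ and $d>1$. Let $S$ be the upper hemisphere and $v(t,\theta)=e^{at}u(e^t\theta)$. In this section $\nabla$ and $\Delta$ act on $S$. We have
$$W\,dx=e^{td}\big((v_t-av)^2+|\nabla v|^2+v^{p+1}\big)\,dt\,d\theta .$$
So Proposition 5.2 and Hölder's inequality give
$$\int_T^{T+1}\!\!\int_S\big(v_t^2+|\nabla v|^2+v^2+v^{p+1}\big)\le C\qquad\text{for all }T. \tag{6.1}$$
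By (2.4), it follows that $v_t\in L^2(\mathbb R\times S)$.

We use the Pohozaev identity on the hemisphere, as in [BPV]. Let $\phi=\theta_n$. Its Hessian is $-\phi$ times the metric, so $\Delta\phi=-(n-1)\phi$. Its outward normal derivative on $\partial S$ is $-1$. Write $\mathcal N=\Delta v-\ell v+v^p$. Since $v=0$ on $\partial S$, integration by parts gives
$$\int_S\mathcal N\,\nabla\phi\cdot\nabla v=-\frac12\int_{\partial S}|\nabla v|^2+\int_S\phi\Big(-\frac{n-3}2|\nabla v|^2-\frac{(n-1)\ell}2v^2+\frac{n-1}{p+1}v^{p+1}\Big),$$
$$\int_S\mathcal N\,\phi v=\int_S\phi\Big(-|\nabla v|^2-\Big(\frac{n-1}2+\ell\Big)v^2+v^{p+1}\Big).$$
Put $Z=\nabla\phi\cdot\nabla v-\frac{n-1}{p+1}\phi v$. Using $(n-1)\kappa-1=\kappa(d-1)$ and $(p-1)\ell-(n-1)=d-1$, we get
$$-\int_S\mathcal NZ=\frac12\int_{\partial S}|\nabla v|^2+(d-1)\int_S\phi\Big(\kappa|\nabla v|^2+\frac{n-1}{2(p+1)}v^2\Big). \tag{6.2}$$

By (2.2), $-\mathcal N=v_{tt}+d\,v_t$. Since $v_t=0$ on $\partial S$, we also have
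$$\int_Sv_tZ_t=(n-1)\kappa\int_S\phi v_t^2\ge0 .$$
Let $0\le\zeta(t)\le1$ be a smooth cutoff that equals $1$ on $[T,T+1]$, is supported in $[T-1,T+2]$, and has $|\zeta'|\le2$. Multiply (6.2) by $\zeta$ and integrate by parts in $t$. With (6.1) and $d>1$, this yields
$$c\int_T^{T+1}\!\!\int_S\phi|\nabla v|^2\le\iint(d\cdot\zeta-\zeta')\,v_tZ\le C\|v_t\|_{L^2([T-1,T+2]\times S)} .$$
The right-hand side tends to $0$ as $T\to\infty$.

It remains to remove the weight $\phi$. The region $\{T<t<T+1,\ \phi<\delta\}$ corresponds to a subset of $D(0,R,\delta R)$ with $R=e^{T+1}$. By Proposition 5.2, the integral of $|\nabla v|^2$ over this region is at most $C\delta$, uniformly in $T$. Letting first $T\to\infty$ and then $\delta\to0$, we find
$$\int_T^{T+1}\!\!\int_S|\nabla v|^2\to0\qquad\text{as }T\to\infty .$$
By Poincaré's inequality on $S$, the same holds for $v^2$.

Now (2.4) forces $v_t\equiv0$. Since $v\to0$ as $t\to-\infty$, we get $u\equiv0$, a contradiction. ∎

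## 7. Proof of Theorem 2

Parts (b) and (c) follow from (a) by (Z) and (BV). We prove (a), treating both cases together. Here $n=3$ and $d=1-2a\in(0,1)$.

Let $v(t,\theta)=e^{at}u(e^t\theta)$ on $S=\mathbb S^2$. Let $T\to+\infty$ in the exterior case, and $T\to-\infty$ in the punctured case. Theorem 3, applied on the balls $B_{|x|/4}(x)$, gives the bound (6.1) for large $|T|$. So the monotone function $H$ of (2.3) has bounded averages over unit intervals, and hence a finite limit. Therefore
$$\int_{T-2}^{T+2}\!\int_Sv_t^2\to0. \tag{7.1}$$

Suppose that $|x_j|^au(x_j)\to\infty$, where $|x_j|\to\infty$ or $|x_j|\to0$ respectively. Choose rotations $O_j$ with $O_je_3=x_j/|x_j|$, and put
$$u_j(y)=|x_j|^au(|x_j|O_jy),\qquad\mathcal A=\{\tfrac14<|y|<4\}.$$
Then $u_j(e_3)\to\infty$, and $(u_j)$ is bounded in $H^1(\mathcal A)\cap L^{p+1}(\mathcal A)$. By (7.1), $au_j+y\cdot\nabla u_j\to0$ in $L^2(\mathcal A)$. A subsequence therefore converges in $L^2(\mathcal A)$ to a function $U\in L^{p+1}(\mathcal A)$ that is homogeneous of degree $-a$.

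Fix $0<r<1/4$. For large $j$, Lemma 2.2 gives $\int_{B_r(e_3)}|\nabla u_j|^2>\varepsilon_0r^d$. By Theorem 3, $\langle u_j\rangle_{B_r(e_3)}\ge cr^{-a}$. This bound passes to $U$, and Jensen's inequality gives
$$\int_{B_r(e_3)}U^{p+1}\ge cr^{3-a(p+1)}=cr^d .$$
By homogeneity, the same lower bound holds on $B_{\lambda r}(\lambda e_3)$ for each $\lambda\in[1,2]$. We can choose at least $c/r$ of these balls pairwise disjoint. Hence
$$\int_{\mathcal A}U^{p+1}\ge cr^{d-1}=cr^{-2a}.$$
Letting $r\to0$ contradicts $U\in L^{p+1}(\mathcal A)$. ∎

## References

[ADHR] A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, *Geom. Funct. Anal.* 29 (2019).

[BFS] N. Beuvin, A. Farina, B. Sciunzi, Monotonicity for solutions to semilinear problems in epigraphs, arXiv:2502.04805.

[BPV] M.-F. Bidaut-Véron, A. Ponce, L. Véron, Isolated boundary singularities of semilinear elliptic equations, *Calc. Var. PDE* 40 (2011).

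[BV] M.-F. Bidaut-Véron, L. Véron, Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations, *Invent. Math.* 106 (1991).

[CGS] L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, *Comm. Pure Appl. Math.* 42 (1989).

[CHZ] Z. Cheng, L.-H. Huang, W. Zou, Nonexistence of positive solutions stable outside a compact set for the Lane–Emden system in a half-space, arXiv:2611.10421.

[CLZ] Z. Chen, C.-S. Lin, W. Zou, Monotonicity and nonexistence results to cooperative systems in the half space, *J. Funct. Anal.* 266 (2014).

[D] E. N. Dancer, Some notes on the method of moving planes, *Bull. Austral. Math. Soc.* 46 (1992).

[DFP] L. Dupaigne, A. Farina, T. Petitt, Liouville-type theorems for the Lane–Emden equation in the half-space and cones, *J. Funct. Anal.* 284 (2023).

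[DSS] L. Dupaigne, B. Sirakov, P. Souplet, A Liouville-type theorem for the Lane–Emden equation in a half-space, *Int. Math. Res. Not.* (2022); arXiv:2003.11466.

[EL] M. J. Esteban, P.-L. Lions, Existence and non-existence results for semilinear elliptic problems in unbounded domains, *Proc. Roy. Soc. Edinburgh Sect. A* 93 (1982).

[F] A. Farina, On the classification of solutions of the Lane–Emden equation on unbounded domains of $\mathbb R^N$, *J. Math. Pures Appl.* 87 (2007).

[GS1] B. Gidas, J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, *Comm. PDE* 6 (1981).

[GS2] B. Gidas, J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, *Comm. Pure Appl. Math.* 34 (1981).

[H] R. Hamilton, A matrix Harnack estimate for the heat equation, *Comm. Anal. Geom.* 1 (1993).

[LS] Y. Li, P. Souplet, Liouville theorem for monotone solutions of the Lane–Emden system in a half-space, arXiv:2611.02113.

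[P] F. Pacard, Partial regularity for weak solutions of a nonlinear elliptic equation, *Manuscripta Math.* 79 (1993).

[Si] L. Simon, Schauder estimates by scaling, *Calc. Var. PDE* 5 (1997).

[St] D. Stolyarov, Dimension estimates for vectorial measures with restricted spectrum, *J. Funct. Anal.* 284 (2023).

[Z] H. Zou, Symmetry of positive solutions of $\Delta u+u^p=0$ in $\mathbb R^n$, *J. Differential Equations* 120 (1995).
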